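\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{rem}[df]{Remark}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{conj}[df]{Conjecture}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Bounds on level structures of abelian varieties independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the level structures of abelian varieties over complex function fields independently of their dimension. If a non-isotrivial abelian variety over a curve of gonality $d$ has a full level $n$ structure, then $n\leq e^{2000d}$. We also show that $n\leq 8$ when the curve has genus at most one, and that for $n\geq 18$ and every $g$, all subvarieties of $\mc A_g(n)$ are of general type. The gonality bound comes from a domination of the Toledo invariant by the energy, which rests on an inequality on adjoint orbits of pairs of integer matrices.
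\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $C$ be a smooth projective complex curve with function field $K$, and let $A$ be a non-isotrivial abelian variety of dimension $g$ over $K$. We say that $A$ has a \emph{full level $n$ structure} if all its $n$-torsion points are $K$-rational. Two kinds of bounds on $n$ are known. Nadel \cite{Nadel}, Noguchi \cite{Noguchi} and Hwang--To \cite{HT} used the hyperbolicity of the moduli space $\mc A_g(n)$ to bound $n$ in terms of $g$ and the gonality of $C$. Litt \cite{Litt1,Litt2} used Galois actions on fundamental groups to bound the power of a fixed prime dividing $n$. His bound is independent of $g$, but depends on the curve and on the points of bad reduction. The problem of obtaining both uniformities at once is left open in \cite{Litt1}. In this paper we solve it for abelian varieties.

Our approach has a parallel in the domination results of Dai--Li \cite{DaiLi}. Generalizing a theorem of Ness, they bound a unitarily invariant function from below along an adjoint orbit by an invariant of the orbit. The harmonic metric selects a point of the orbit, and the inequality becomes a comparison between energy and topological invariants. We work with a different orbit and a different inequality. Our orbit is that of a pair of monodromy matrices, and it is constrained by a congruence instead of by a Hitchin fiber. The main difficulty is that every estimate must be free of the rank.

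\subsection{Main results}
We say that the level structure of $A$ is of \emph{type $(n,m)$} if $(\sigma_1-1)\cdots(\sigma_m-1)$ annihilates $A[n]$ for all $\sigma_1,\dots,\sigma_m\in\operatorname{Gal}(\overline K/K)$. Type $(n,1)$ is a full level $n$ structure.

\begin{thm}\label{MainIntro}(Theorem \ref{main})
Let $A$ be a non-isotrivial abelian variety, of any dimension, over the function field of a complex curve of gonality $d$. If $A$ has a level structure of type $(n,m)$, then
$$n\leq e^{2000\,md}.$$
\end{thm}

\begin{rem}
For full level structures, Brunebarbe \cite{Br2} proved $n\leq 6gd$ in the principally polarized case. This is better than Theorem \ref{MainIntro} unless $g$ is very large compared with $d$. Looper--Yap \cite{LY} bounded the whole torsion subgroup of a traceless abelian variety in terms of $g$ and $d$; see also Bakker--Tsimerman \cite{BT} and Gao--Gu \cite{GG}. To our knowledge, all earlier bounds that are uniform in the curve depend on $g$.
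\end{rem}

\begin{rem}
Uniformity in the gonality is also the subject of Question 4.3.5 of \cite{Litt2}. That question concerns Frobenius eigenvectors in convergent group rings. We do not answer it in that form, and we say nothing about positive characteristic.
\end{rem}

Theorem \ref{MainIntro} follows from a statement about arbitrary local systems. Let $V$ be an integral local system on an open subset of $C$, with a flat nondegenerate Hermitian form. If its monodromy is trivial modulo $n\geq256$, we show in Proposition \ref{domination} that its Toledo invariant $T(V)$ and the energy $\mc E(h)$ of any Hermitian metric satisfy
$$|T(V)|\leq\Big(\frac{768\,d}{\log n}\Big)^2\mc E(h).$$
For the Hodge metric of a family of abelian varieties one has $|T(V)|=\mc E(h)/2\pi$.

\subsection{Low genus curves and subvarieties}
A second estimate, based on theta constants, gives small constants for curves of low genus. It also applies to bases of higher dimension.

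\begin{thm}\label{GenusIntro}(Theorem \ref{genus})
A non-isotrivial abelian variety over the function field of a complex curve of genus at most one has no full level $n$ structure with $n\geq 9$.
\end{thm}

\begin{thm}\label{GeneralTypeIntro}(Theorem \ref{generaltype})
For $n\geq 18$ and every $g$, every irreducible subvariety of $\mc A_g(n)$ of positive dimension is of general type.
\end{thm}

\begin{rem}
Nadel \cite{Nadel} proved the statement of Theorem \ref{GenusIntro} with a threshold quadratic in $g$. Brunebarbe \cite{Br1,Br2} proved both statements with thresholds linear in $g$. The modular curve $X(6)$ has genus one, so neither threshold can be smaller than $7$.
\end{rem}

\subsection{Key step}
Let $a,b$ preserve a nondegenerate Hermitian form, and let $\delta(a,b)$ be the Toledo invariant of the pair of pants with boundary holonomies $a$, $b$, $(ab)^{-1}$. It depends only on the conjugacy class of the pair. We compare it with the function
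$$D_R(u)=\sum_j\big(\log s_j(u)-R\big)_+,$$
where the $s_j(u)$ are the singular values of $u$ and $x_+=\max(x,0)$.

\begin{thm}(Theorem \ref{key})
Suppose that $a,b$ are integer matrices congruent to the identity modulo $n\geq 256$, and put $R=\frac14\log n$. Then for every invertible complex matrix $x$,
$$D_R(xax^{-1})+D_R(xbx^{-1})\geq R\,|\delta(a,b)|.$$
\end{thm}

The size of the matrices does not appear, and singular values below $e^R$ do not contribute. The second feature allows us to sum the inequality over all scales of a dyadic subdivision of the Riemann sphere.

\subsection{Further questions}
We expect the dimension to play no role in higher weight either.
\begin{conj}
For all $w$ and $d$ there is $n_0$ with the following property. Let $V$ be a polarized integral variation of Hodge structure on a curve of gonality at most $d$, of any rank, with Hodge numbers supported in an interval of length $w$. If its monodromy is trivial modulo some $n\geq n_0$, then $V$ is constant.
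\end{conj}
Our proof does not reach this, because in higher weight the energy is not a multiple of a Toledo invariant. We also do not know whether the exponential in Theorem \ref{MainIntro} can be replaced by a polynomial.

\subsection{Organization}
Section \ref{orbits} introduces rotation numbers and states the orbit inequality, which is proved in Section \ref{orbitproof}. In Section \ref{results} we state Proposition \ref{domination} and deduce Theorem \ref{MainIntro}. Section \ref{dominationproof} contains the proof of that proposition. Section \ref{lowgenus} proves Theorems \ref{GenusIntro} and \ref{GeneralTypeIntro} and can be read independently.

\section{An inequality on adjoint orbits}\label{orbits}
\subsection{Rotation numbers}
The material of this subsection is classical; see Burger--Iozzi--Wienhard \cite{BIW} for a general treatment.

Let $E$ be a complex vector space of dimension $N$ with a nondegenerate Hermitian form $q$, and let $G=U(q)$. For $u\in G$, the generalized eigenspaces of $\lambda$ and $\mu$ are $q$-orthogonal unless $\lambda\bar\mu=1$. So if $|\lambda|=1$, the form $q$ is nondegenerate on the generalized eigenspace $E_\lambda$. Let $\sigma_u(\lambda)\in\mb Z$ be its signature, and set
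$$\chi(u)=\prod_{|\lambda|=1}\lambda^{\sigma_u(\lambda)}\in S^1.$$

\begin{lem}\label{chi}
The function $\chi$ is continuous and invariant under conjugation, and $\chi(u^{-1})=\chi(u)^{-1}$. If $E=E_+\oplus E_-$ is an orthogonal decomposition into a positive and a negative subspace, then $\chi=\det_{E_+}/\det_{E_-}$ on $U(E_+)\times U(E_-)$.
\end{lem}
\begin{proof}
Only continuity needs an argument. Let $u'\to u$, and let $\lambda\in S^1$ be an eigenvalue of $u$. Take a small disc around $\lambda$ that is invariant under $z\mapsto1/\bar z$. The sum of the generalized eigenspaces of $u'$ for the eigenvalues in this disc converges to $E_\lambda$, so it has signature $\sigma_u(\lambda)$. A pair of eigenvalues $\mu,1/\bar\mu$ off the circle contributes two isotropic subspaces in duality, hence signature zero. Thus the integers $\sigma_{u'}(\lambda')$, for $\lambda'\in S^1$ in the disc, are bounded and add up to $\sigma_u(\lambda)$. The corresponding factors of $\chi(u')$ therefore have product converging to $\lambda^{\sigma_u(\lambda)}$.
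\end{proof}

Let $\widetilde G$ be the universal cover of the connected group $G$. Let $r:\widetilde G\to\mb R$ be the continuous function with $\chi=e^{2\pi ir}$ and $r(1)=0$. By connectedness, $r$ is invariant under conjugation, $r(\tilde u^{-1})=-r(\tilde u)$, and $r(z\tilde u)=r(z)+r(\tilde u)$ for $z\in\pi_1(G)$. Hence
$$\delta(a,b)=r(\tilde a\tilde b)-r(\tilde a)-r(\tilde b)$$
does not depend on the lifts $\tilde a,\tilde b$ of $a,b\in G$.

\subsection{The inequality}
Fix a positive definite Hermitian metric on $E$, not necessarily related to $q$. Write $s_1(u)\geq\dots\geq s_N(u)$ for the singular values of $u\in\operatorname{End}(E)$. For $u$ invertible and $R>0$, put $D_R(u)=\sum_j(\log s_j(u)-R)_+$. Conjugating $u$ amounts to changing the metric.

\begin{thm}\label{key}
Let $E=\Lambda\otimes\mb C$ for a lattice $\Lambda$, and let $a,b\in G$ preserve $\Lambda$. Suppose that every product of $m$ factors from $\{a-1,b-1\}$ maps $\Lambda$ into $n\Lambda$, where $n\geq256^m$. Put $R=\frac{\log n}{4m}$. Then for every $x\in GL(E)$,
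$$D_R(xax^{-1})+D_R(xbx^{-1})\geq R\,|\delta(a,b)|.$$
\end{thm}

\section{Proof of Theorem \ref{key}}\label{orbitproof}
Write $A=a-1$ and $B=b-1$ in this section. We compare both sides of the inequality with one integer attached to the orbit.

\begin{df}
Let $P(x,y)=\det\big(1+x(A+B)+yAB\big)$. The degree $k(a,b)$ of the pair is the largest value of $i+2j$ among the monomials $x^iy^j$ that occur in $P$.
\end{df}

For example, $k(a,b)=0$ if $a$ and $b$ generate a unipotent group.

\subsection{Rotation numbers and the degree}
\begin{lem}\label{crofton}
Let $u_t$, $t\in[0,1]$, be a path in $G$ whose entries are rational functions of $t$ without poles on $[0,1]$. Suppose that for each $\eta\in S^1\setminus\{1\}$ the function $\det(u_t-\eta)$ has at most $l$ zeros in $[0,1]$, counted with multiplicity. Then the total variation of $\arg\chi(u_t)$ is at most $2\pi l$.
\end{lem}
\begin{proof}
The eigenvalues of $u_t$ are algebraic functions of $t$. Cut $[0,1]$ at finitely many points so that on each open interval the distinct eigenvalues $\lambda_i(t)$ are real analytic, have constant multiplicities $m_i$, and stay either on or off the unit circle. For those on the circle, $\sigma_{u_t}(\lambda_i(t))$ is constant and has absolute value at most $m_i$.

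Since $\chi(u_t)$ is continuous, the variation of its argument is at most the sum, over all intervals and all $\lambda_i$ on the circle, of $m_i\cdot\operatorname{length}(\lambda_i)$. By the area formula this sum equals
$$\int_{S^1}\sum m_i\,\#\{t:\lambda_i(t)=\eta\}\,|d\eta|.$$
Each solution of $\lambda_i(t)=\eta$ is a zero of $\det(u_t-\eta)$ of order at least $m_i$. So the integrand is at most $l$.
\end{proof}

\begin{prop}\label{deltadegree}
For all $a,b\in G$ we have $|\delta(a,b)|\leq2k(a,b)$.
\end{prop}
\begin{proof}
Choose $\kappa\in\mb C$ with $\operatorname{Re}\kappa=\frac12$ such that $1+\beta A$ and $1+\beta B$ are invertible for all $\beta$ in the segment $[0,\kappa]$. Only finitely many $\kappa$ are excluded. For $t\in[0,1]$ put $\beta=(1-t)\kappa$ and $\alpha=\beta+t$, so that $\alpha=1-\bar\beta$. Define
$$a_t=(1+\beta A)^{-1}(1+\alpha A),\qquad b_t=(1+\alpha B)(1+\beta B)^{-1}.$$
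These paths go from $1$ to $a$ and from $1$ to $b$.

Let $\dagger$ denote the adjoint for $q$. Since $A^\dagger=-a^{-1}A$, we have
$$(1+\beta A)^\dagger=a^{-1}(1+\alpha A),\qquad(1+\alpha A)^\dagger=a^{-1}(1+\beta A).$$
Thus $a_t\in G$, and likewise $b_t\in G$. Using these paths as lifts, we see that $2\pi|\delta(a,b)|$ is at most the sum of the variations of $\arg\chi$ along $a_tb_t$, $a_t$ and $b_t$.

Fix $\eta\in S^1\setminus\{1\}$, and put
$$x(t)=\frac{\alpha-\eta\beta}{1-\eta},\qquad y(t)=\frac{\alpha^2-\eta\beta^2}{1-\eta}.$$
These are polynomials in $t$ of degrees at most $1$ and $2$. We have
$$(1+\beta A)(a_tb_t-\eta)(1+\beta B)=(1-\eta)\big(1+x(t)(A+B)+y(t)AB\big).$$
So the zeros of $\det(a_tb_t-\eta)$ in $[0,1]$ are those of $P(x(t),y(t))$. This polynomial has degree at most $k(a,b)$, and it does not vanish at $t=0$ because $a_0b_0=1$.

In the same way, $\det(a_t-\eta)$ has at most $\deg_x\det(1+xA)$ zeros, and $\det(b_t-\eta)$ has at most $\deg_x\det(1+xB)$ zeros. These two numbers add up to $\deg_xP(x,x^2)\leq k(a,b)$. Lemma \ref{crofton} now gives the result.
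\end{proof}

\subsection{The degree of an integral pair}
The next argument uses the fact that a nonzero integer cannot be small, applied to a product of nonzero eigenvalues. The same device appears in L\"uck's approximation theorem \cite{Luck}.

\begin{prop}\label{degreebound}
Under the assumptions of Theorem \ref{key}, for any metric on $E$,
$$2R\,k(a,b)\leq D_R(a)+D_R(b).$$
\end{prop}
\begin{proof}
Let $k=k(a,b)$, which we may assume positive. For $z\in\mb C$ consider the endomorphism
$$M_z=\begin{pmatrix}B&zB\\A&A\end{pmatrix}=\begin{pmatrix}B&0\\0&A\end{pmatrix}\begin{pmatrix}1&z\\1&1\end{pmatrix}$$
of $E\oplus E$. The two upper blocks of $1+tM_z$ commute, so
$$\det(1+tM_z)=\det\big((1+tA)(1+tB)-zt^2AB\big)=P\big(t,(1-z)t^2\big).$$
This has degree $k$ in $t$, and its leading coefficient $e(z)$ is a nonzero element of $\mb Z[z]$. Whenever $e(z)\neq0$, the matrix $M_z$ has exactly $k$ nonzero eigenvalues, counted with multiplicity, and their product is $e(z)$.

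Choose a root of unity $z$ with $e(z)\neq0$. In a basis of $\Lambda$, the entries of $M_z^m/n$ are algebraic integers. Hence so is $\mu^m/n$ for each eigenvalue $\mu$ of $M_z$, and so is $e(z)^m/n^k$. After replacing $z$ by a Galois conjugate, we obtain
$$|e(z)|\geq n^{k/m}=e^{4Rk}.$$

On the other hand, Weyl's inequality gives $|e(z)|\leq s_1(M_z)\cdots s_k(M_z)$. Since $|z|=1$, we have $s_j(M_z)\leq2s_j(B\oplus A)$. Moreover
$$s_j(B\oplus A)\leq s_j(b\oplus a)+1\leq2\max\big(1,s_j(b\oplus a)\big).$$
Finally, $\log\max(1,s)\leq R+(\log s-R)_+$ for every $s>0$. Together these give
$$4Rk\leq k(\log4+R)+D_R(a)+D_R(b).$$
The assumption $n\geq256^m$ means $\log4\leq R$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Conjugation by $x$ is a change of metric. Combine Propositions \ref{deltadegree} and \ref{degreebound}.
\end{proof}

\section{Domination results}\label{results}
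\subsection{Toledo invariant and energy}
Let $X$ be the complement in $C$ of a nonempty finite set of punctures. Let $(V,D)$ be a flat complex vector bundle on $X$ with a flat nondegenerate Hermitian form $q$. Since $X$ retracts onto a graph and $G$ is connected, we may fix a smooth trivialization of $(V,q)$.

Parallel transport along a path then defines a path in $G$ starting at $1$, hence an element of $\widetilde G$. This element depends only on the homotopy class of the path with fixed endpoints. For a closed curve $c$, let $r(c)$ be the value of $r$ on it. The number $r(c)$ depends only on the free homotopy class of $c$, changes sign with the orientation, and vanishes if $c$ is contractible. The \emph{Toledo invariant} is
$$T(V)=-\sum_pr(c_p),$$
where $c_p$ is a small positively oriented circle around the puncture $p$. Up to normalization this is the invariant of \cite{BIW}. It does not depend on the trivialization, because $\sum_pc_p$ is null-homologous.

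For a smooth positive definite Hermitian metric $h$ on $V$, write $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ self-adjoint. The \emph{energy} of $h$ is
$$\mc E(h)=\int_X\big(|\Psi(\partial_x)|^2+|\Psi(\partial_y)|^2\big)\,dx\,dy,$$
where $x+iy$ is a local holomorphic coordinate and $|\cdot|$ is the Hilbert--Schmidt norm. The following proposition will be proved in Section \ref{dominationproof}.

\begin{prop}\label{domination}
Let $V=V_{\mb Z}\otimes\mb C$ for a local system of lattices $V_{\mb Z}$. Suppose that
$$(\gamma_1-1)\cdots(\gamma_m-1)\equiv0\pmod n$$
for all $\gamma_1,\dots,\gamma_m$ in its monodromy group, where $n\geq256^m$. If $C$ has a map of degree $d$ onto $\mb P^1$, then for every metric $h$,
$$|T(V)|\leq\Big(\frac{768\,md}{\log n}\Big)^2\mc E(h).$$
\end{prop}

\subsection{Level structures and gonality}
Let $\mc A\to X$ be a polarized abelian scheme, and let $V_{\mb Z}$ be its first cohomology. The polarization gives a flat Hermitian form $q$ and an orthogonal Hodge decomposition $V=F\oplus\overline F$, with $q$ positive on $F$ and negative on $\overline F$. For the Hodge metric $h$ we have $\Psi=\theta+\theta^*$, where the Higgs field $\theta=\Phi\,dz$ maps $F$ to $\overline F$.

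\begin{lem}\label{hodge}
The energy of the Hodge metric is finite, and $|T(V)|=\mc E(h)/2\pi$.
\end{lem}
\begin{proof}
Removing more points changes neither side, so we may assume that $X$ is hyperbolic. By the Schwarz lemma for period maps \cite{GS}, the metric $|\Phi|^2|dz|^2$ is dominated by a multiple of the hyperbolic metric. Thus $\mc E(h)=4\int_X|\Phi|^2dx\,dy$ is finite, and the integral of $|\Psi|$ along $c_p$ tends to zero as $c_p$ shrinks.

Trivialize $V$ by unitary frames of $F$ and $\overline F$, and let $\omega_+,\omega_-$ be the connection forms of $\nabla$ in these frames. Let $u_t$ and $k_t$ be the parallel transports of $D$ and $\nabla$ along $c_p$. Then $k_t$ lies in the compact group $U(g)\times U(g)$, and $k_t^{-1}u_t\to1$ uniformly in $t$ as $c_p$ shrinks. By Lemma \ref{chi} and uniform continuity,
$$r(c_p)=\frac i{2\pi}\oint_{c_p}(\tr\omega_+-\tr\omega_-)+o(1).$$
Flatness of $D$ gives $i\,d\tr\omega_+=-i\,d\tr\omega_-=2|\Phi|^2dx\wedge dy$. By Stokes' theorem, $|T(V)|=\frac2\pi\int_X|\Phi|^2dx\,dy$.
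\end{proof}

\begin{thm}\label{main}
Let $A$ be a non-isotrivial abelian variety over the function field of a complex curve $C$ of gonality $d$. If $A$ has a level structure of type $(n,m)$, then $n\leq e^{2000\,md}$.
\end{thm}
\begin{proof}
We may assume $n\geq256^m$. Spread $A$ out to a polarized abelian scheme over some $X\subset C$. Since $V_{\mb Z}/n$ is dual to $A[n]$, the congruence in Proposition \ref{domination} holds. Since $A$ is not isotrivial, $\theta\neq0$, and so $0<\mc E(h)<\infty$. Proposition \ref{domination} and Lemma \ref{hodge} give
$$\log n\leq768\sqrt{2\pi}\,md<2000\,md.\qedhere$$
\end{proof}

Half of the torsion is already enough.

\begin{cor}
Let $A$ be as in Theorem \ref{main} and principally polarized. Suppose that a subgroup $H\subset A[n]$ consists of $K$-rational points and contains its orthogonal $H^\perp$ for the Weil pairing. Then $n\leq e^{4000\,d}$.
\end{cor}
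\begin{proof}
Each $\sigma\in\operatorname{Gal}(\overline K/K)$ preserves the pairing and fixes $H$ pointwise. So $\sigma-1$ kills $H$ and maps $A[n]$ into $H^\perp\subset H$. The level structure is therefore of type $(n,2)$.
\end{proof}

\section{Proof of Proposition \ref{domination}}\label{dominationproof}
Let $\pi:C\to\mb P^1$ have degree $d$, and put $R=\frac{\log n}{4m}$. Let $S\subset\mb C$ be the set of finite critical values and finite images of punctures. Adding punctures changes neither $T(V)$ nor $\mc E(h)$, so we may assume $X=\pi^{-1}(\mb C\setminus S)$. After rescaling, $S\subset(-1,1)^2$. We use the coordinate $x+iy$ of $\mb C$, and the Euclidean length $ds$, on $X$ by pullback.

\subsection{Singular values of the holonomy}
Along a curve with unit tangent vector $\xi$, define for $\lambda>0$
$$f_\lambda=\sum_j\big(s_j(\Psi(\xi))-\lambda\big)_+.$$
This does not depend on the direction in which the curve is traversed.

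\begin{lem}\label{transport}
Let $u$ be the holonomy of a piecewise smooth loop $c$ of length at most $L$. With respect to $h$ at the base point,
$$D_R(u)\leq\int_cf_{R/L}\,ds.$$
\end{lem}
\begin{proof}
Let $l$ be the number of singular values of $u$ greater than $e^R$. A nonzero parallel section $v$ of $\bigwedge^lV$ along $c$ satisfies
$$\frac d{ds}\log|v|=-\frac{\langle\Psi(\xi)v,v\rangle}{|v|^2}\leq\sum_{j\leq l}s_j(\Psi(\xi)).$$
The operator norm of $\bigwedge^lu$ is $s_1(u)\cdots s_l(u)$. Therefore
$$D_R(u)=\sum_{j\leq l}\log s_j(u)-lR\leq\int_c\sum_{j\leq l}\Big(s_j(\Psi(\xi))-\frac RL\Big)ds\leq\int_cf_{R/L}\,ds.\qedhere$$
\end{proof}

\subsection{Graphs}
For a finite graph $Y\subset X$ without isolated vertices, let $T(Y)$ be the sum of $r(c)$ over the oriented boundary circles $c$ of a regular neighborhood of $Y$.

\begin{lem}\label{graph}
If $Y$ has $e$ edges and total length at most $L$, then
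$$|T(Y)|\leq\frac{16e}R\int_Yf_{R/4L}\,ds.$$
\end{lem}
\begin{proof}
We may treat each component separately, so assume that $Y$ is connected. Choose a base vertex and a spanning tree. To an oriented edge $\varepsilon$ attach the based loop $\gamma_\varepsilon$ that goes to $\varepsilon$ in the tree, crosses it, and returns in the tree.

A boundary circle is freely homotopic to a closed edge path $\varepsilon_1\cdots\varepsilon_l$, hence to the concatenation of $\gamma_{\varepsilon_1},\dots,\gamma_{\varepsilon_l}$. By the definition of $\delta$, its value of $r$ is $\sum_ir(\gamma_{\varepsilon_i})$ plus $l-1$ terms $\delta(a,b)$. In each term, $a$ is the holonomy of some $\gamma_{\varepsilon_{i+1}}$ and $b$ is the holonomy of the concatenation of $\gamma_{\varepsilon_1},\dots,\gamma_{\varepsilon_i}$.

Each oriented edge occurs exactly once in the boundary, and opposite edges give inverse loops. So the numbers $r(\gamma_\varepsilon)$ cancel, and $T(Y)$ is a sum of at most $2e$ terms $\delta(a,b)$.

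Each of the loops just described is homotopic to a path in the tree, followed by part of a boundary path, followed by a path in the tree. This loop runs along every edge at most four times. Lemma \ref{transport} bounds both $D_R(a)$ and $D_R(b)$ by $4\int_Yf_{R/4L}\,ds$. Theorem \ref{key} then gives $|\delta(a,b)|\leq\frac8R\int_Yf_{R/4L}\,ds$.
\end{proof}

\subsection{Dyadic subdivision}
\begin{proof}[Proof of Proposition \ref{domination}]
For $w\in[-1,1]^2$ let $Q_0=[-2,2]^2+w$. Its interior contains $S$. Subdivide it repeatedly into four equal squares. The squares of generation $i$ have side $\ell_i=2^{2-i}$. Fix $M\geq1$, independent of $w$, so that each square of generation $M$ contains at most one point of $S$. For almost every $w$, no side of any of these squares meets $S$, and we only consider such $w$.

Step 1: We write $T(V)$ as a telescoping sum. For a square $Q$, let $t(Q)$ be the sum of $r(c)$ over the components $c$ of $\pi^{-1}(\partial Q)$, with $\partial Q$ oriented counterclockwise.

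If $Q$ has generation $M$, each such component is contractible or is homotopic to one of the circles $c_p$. Thus $t(Q)=\sum_{\pi(p)\in Q}r(c_p)$. Similarly $t(Q_0)=-\sum_{\pi(p)=\infty}r(c_p)$.

For $Q$ of generation less than $M$, with children $Q_1,\dots,Q_4$, put $Y_Q=\pi^{-1}(\partial Q_1\cup\dots\cup\partial Q_4)$. Then $T(Y_Q)=t(Q)-\sum_jt(Q_j)$. Adding these identities, we get
$$T(V)=\sum_QT(Y_Q),$$
where $Q$ runs over the squares of generations $0,\dots,M-1$.

Step 2: We estimate each generation. If $Q$ has generation $i-1$, the graph $Y_Q$ has $12d$ edges of length $\ell_i$. Put $\lambda_i=R/(48d\ell_i)$. Lemma \ref{graph} gives
$$|T(Y_Q)|\leq\frac{192d}R\int_{Y_Q}f_{\lambda_i}\,ds.$$
Let $\mc G_i$ be the preimage in $X$ of the horizontal and vertical lines through the points of $w+\ell_i\mb Z^2$. Each edge of $\mc G_i$ lies in at most two of the graphs $Y_Q$ with $Q$ of generation $i-1$. Hence
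$$|T(V)|\leq\frac{384d}R\sum_{i=1}^M\int_{\mc G_i}f_{\lambda_i}\,ds.$$

Step 3: We average over $w$. For $i\geq1$, the side length $2$ of $[-1,1]^2$ is a multiple of $\ell_i$. So the mean value of $\int_{\mc G_i}f_{\lambda_i}ds$ is
$$\frac1{\ell_i}\int_X\sum_j\Big[\big(s_j(\Psi(\partial_x))-\lambda_i\big)_++\big(s_j(\Psi(\partial_y))-\lambda_i\big)_+\Big]dx\,dy.$$
The numbers $1/\ell_i$ are distinct powers of two. So for every $s\geq0$,
$$\sum_i\frac{(s-\lambda_i)_+}{\ell_i}\leq s\sum_{1/\ell_i<48ds/R}\frac1{\ell_i}\leq\frac{96d}R\,s^2.$$
The squares of the singular values add up to the square of the Hilbert--Schmidt norm. We conclude that
$$|T(V)|\leq\frac{384d}R\cdot\frac{96d}R\,\mc E(h)=\Big(\frac{768\,md}{\log n}\Big)^2\mc E(h).\qedhere$$
\end{proof}

\section{Low genus curves and subvarieties}\label{lowgenus}
In this section the dimension is removed in another way: we weight each boundary divisor by the rank of its local monodromy.

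Let $\overline X$ be a smooth projective variety of positive dimension, and let $D=\sum D_i$ be a simple normal crossing divisor. Let $\mc A\to X=\overline X\setminus D$ be a principally polarized abelian scheme of relative dimension $g$ with a full level $n$ structure, $n\geq3$. The local monodromies are then unipotent, and the Hodge bundle has a canonical extension $F$ to $\overline X$. Put $\lambda=c_1(F)$. We use the following known results.

\begin{enumerate}
\item[(a)] (\cite{FC}) Near a smooth point of $D$ on $D_i=\{t=0\}$, the period matrix in a suitable symplectic basis is
$$\tau=\frac{\log t}{2\pi i}\diag(0,B_i)+\tau_0.$$
Here $B_i$ is a positive definite integer matrix of size $r_i\geq0$, the matrix $\tau_0$ is holomorphic, and the upper left block of $\tau_0$ of size $g-r_i$ has positive definite imaginary part. The normalized differentials $\omega_1,\dots,\omega_g$ form a frame of $F$. The Higgs field $\theta=d\tau$ is a section of $\operatorname{Sym}^2F^\vee\otimes\Omega^1_{\overline X}(\log D)$, whose residue along $D_i$ has rank $r_i$.
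\item[(b)] (\cite{Kawamata,FC}) The bundle $F$ is nef. If the classifying map to $\mc A_g$ is generically finite onto its image, then $\lambda$ is big.
\item[(c)] (\cite{Zuo,Br3}) If a coherent subsheaf $F_0\subset F$ is killed by $\theta$, then $-c_1(F_0)$ is pseudoeffective.
\item[(d)] (\cite{CP}) If a tensor power of $\Omega^1_{\overline X}$ contains a subsheaf with big determinant, then $\overline X$ is of general type.
\end{enumerate}
The level structure implies $B_i\equiv0\pmod n$.

\subsection{An estimate for the boundary}
Over a curve, the first step below is the lower bound for the Faltings height by tropical moments due to de Jong--Shokrieh \cite{dJS}, which extends work of Autissier \cite{Autissier}. We give a direct proof that works in any dimension. The second step is the classical lower bound for the second moment of a Voronoi cell.

\begin{prop}\label{theta}
The class $\lambda-\frac n{2\pi e}\sum_ir_iD_i$ is pseudoeffective.
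\end{prop}
\begin{proof}
For $a\in\mb R^g/\mb Z^g$ put
$$\mu_i(a)=\min_{v\in\mb Z^g}(v+a)^T\diag(0,B_i)(v+a),\qquad I_i=\int_{\mb R^g/\mb Z^g}\mu_i(a)\,da.$$

Step 1: We show that $\lambda-\sum I_iD_i$ is pseudoeffective. Fix an even integer $l$. For $(a,b)\in(\frac1l\mb Z/\mb Z)^{2g}$ consider the theta constant
$$\vartheta[a,b](\tau)=\sum_{v\in\mb Z^g}\exp\big(\pi i(v+a)^T\tau(v+a)+2\pi i(v+a)^Tb\big),$$
which is well defined up to a constant of modulus one. By the transformation formula \cite{Igusa}, the group $Sp(2g,\mb Z)$ permutes the expressions $\vartheta[a,b]^2\,\omega_1\wedge\dots\wedge\omega_g$, again up to such constants.

Let $Z$ be the set of characteristics whose theta constant does not vanish identically on the universal cover of $X$. It is invariant under monodromy. So
$$\Theta=\prod_{(a,b)\in Z}\vartheta[a,b]^2\cdot(\omega_1\wedge\dots\wedge\omega_g)^{\otimes|Z|}$$
is a nonzero multivalued holomorphic section of $(\det F)^{\otimes|Z|}$ with single-valued norm.

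Work near a smooth point of $D$ on $D_i$, and label the characteristics by the basis in (a). Put $y=-\frac1{2\pi}\log|t|$. For a large constant $y_0$, the matrix $\operatorname{Im}\tau-(y-y_0)\diag(0,B_i)$ is uniformly positive definite. Estimating the series term by term gives $|\vartheta[a,b]|^2=O(|t|^{\mu_i(a)})$.

Put $c_i=\sum_{(a,b)\in Z}\mu_i(a)$. Choose smooth metrics on $\det F$ and on each $\mc O(D_i)$, and let $\sigma_i$ be the canonical section of $\mc O(D_i)$. The function
$$\log\|\Theta\|-\sum_ic_i\log\|\sigma_i\|$$
is plurisubharmonic on $X$ with respect to a smooth form in the class $|Z|\lambda-\sum c_iD_i$. It is bounded above near the smooth points of $D$. It therefore extends across those points, and then across the remaining set of codimension two. So $\lambda-\sum(c_i/|Z|)D_i$ is pseudoeffective.

For a fixed $\tau$, the set of $(a,b)\in(\mb R/\mb Z)^{2g}$ with $\vartheta[a,b](\tau)=0$ is the theta divisor, which is closed and has measure zero. Hence $|Z|/l^{2g}\to1$ as $l\to\infty$, and so $c_i/|Z|\to I_i$. Step 1 follows because the pseudoeffective cone is closed.

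Step 2: We show that $I_i\geq nr_i/2\pi e$. Write $r=r_i>0$, $B=B_i$ and $I=I_i$. Then $I=\int_\Omega x^TBx\,dx$, where $\Omega\subset\mb R^r$ is the Voronoi cell of $\mb Z^r$ for $B$, of volume one. For $c>0$, Jensen's inequality gives
$$e^{-cI}\leq\int_\Omega e^{-c\,x^TBx}dx\leq(\pi/c)^{r/2}(\det B)^{-1/2}.$$
Taking $c=r/2I$, we get $I\geq r(\det B)^{1/r}/2\pi e$. Finally $\det B\geq n^r$, since $B/n$ is a positive definite integer matrix.
\end{proof}

\subsection{Curves of genus at most one}
We combine Proposition \ref{theta} with the form of the Arakelov inequality that records the ranks of the residues; compare Jost--Zuo \cite{JZ}.

\begin{thm}\label{genus}
Let $A$ be a non-isotrivial abelian variety over the function field of a complex curve $C$ of genus at most one. If $A$ has a full level $n$ structure, then $n\leq8$.
\end{thm}
\begin{proof}
Assume $n\geq3$. By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization. It is non-isotrivial and has a full level $n$ structure, since $A^\vee[n]$ is the Cartier dual of $A[n]$. So we may assume that we are in the setting of this section with $\overline X=C$. Then $\deg F>0$ by (b).

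Let $F_0\subset F$ be the kernel of $\theta$, and let $k$ be the rank of $F/F_0$. By (c), $\deg F_0\leq0$. The symmetric form $\theta$ descends to a generically nondegenerate form on $F/F_0$. Its determinant is a nonzero meromorphic section of $\det(F/F_0)^{-2}\otimes K_C^k$. By (a), it has a pole of order at most $r_i$ at the point $D_i$, and no other poles. Since $\deg K_C\leq0$, Proposition \ref{theta} gives
$$2\deg F\leq2\deg(F/F_0)\leq k\deg K_C+\sum_ir_i\leq\frac{2\pi e}n\deg F.$$
Hence $n\leq\pi e<9$.
\end{proof}

\subsection{Subvarieties of general type}
As in \cite{Br1,Br2}, the idea is to trade positivity of $\lambda$ against the logarithmic poles of $\theta$. We remove the poles on a subsheaf of $F$, which costs only $r_iD_i$ along each $D_i$.

\begin{thm}\label{generaltype}
In the setting of this section, suppose that $n\geq18$ and that the classifying map is generically finite onto its image. Then $\overline X$ is of general type. In particular, every irreducible subvariety of $\mc A_g(n)$ of positive dimension is of general type.
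\end{thm}
\begin{proof}
Regard $\theta$ as a map $F\to F^\vee\otimes\Omega^1_{\overline X}(\log D)$. Let $F'\subset F$ be the kernel of the residue map $F\to\bigoplus_iF^\vee|_{D_i}$. Then $\theta$ maps $F'$ into $F^\vee\otimes\Omega^1_{\overline X}$. By (a),
$$c_1(F')=\lambda-\sum_ir_iD_i=\Big(1-\frac{2\pi e}n\Big)\lambda+\frac{2\pi e}n\Big(\lambda-\frac n{2\pi e}\sum_ir_iD_i\Big).$$
Since $2\pi e<18$, this class is big by (b) and Proposition \ref{theta}.

Let $F_0$ and $\mc I$ be the kernel and image of $\theta|_{F'}$. By (c), the class $c_1(\mc I)=c_1(F')-c_1(F_0)$ is big. In particular $\mc I$ has positive rank $k$. The inclusion $\mc I\subset F^\vee\otimes\Omega^1_{\overline X}$ gives a nonzero map $\det\mc I\to(F^\vee\otimes\Omega^1_{\overline X})^{\otimes k}$, first outside a set of codimension two and then everywhere. Equivalently, we have a nonzero map
$$\det\mc I\otimes F^{\otimes k}\longrightarrow(\Omega^1_{\overline X})^{\otimes k}.$$
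Its image is $\det\mc I\otimes\mc Q$, for a nonzero torsion-free quotient $\mc Q$ of $F^{\otimes k}$. The bundle $F^{\otimes k}$ is nef by (b), so $c_1(\mc Q)$ is pseudoeffective. The image therefore has big determinant, and $\overline X$ is of general type by (d).

For the last assertion, apply this to a smooth projective model of the subvariety with simple normal crossing boundary, and to the pullback of the universal family.
\end{proof}

\end{document}
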